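\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cond}[theorem]{Condition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title[A converse to Krieger's theorem]{A Converse to Krieger's Theorem for Nonsingular Equivalence Relations and Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an ergodic nonsingular equivalence relation is amenable if and only if all of its flow-preserving extensions are isomorphic. In the non-amenable case these extensions give continuum many factors, no two stably isomorphic, and they cannot be classified by countable structures. This carries theorems of Ioana, Epstein and Bowen--Hoff--Ioana from type $II_1$ to every Krieger type. We deduce the same conclusions for the type $III$ actions of any non-amenable countable group with any prescribed flow. We also remove the unimodularity hypothesis from the Bowen--Hoff--Ioana theorem on actions of non-amenable locally compact groups.
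\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the orbit equivalence of nonsingular actions, and in particular how much information the associated flow carries. For amenable actions of type $III$ it carries all of it. By the theorems of Krieger \cite{Kr} and Connes--Feldman--Weiss \cite{CFW}, the flow determines the orbit equivalence relation, and hence its von Neumann algebra. We prove that this fails above \emph{every} non-amenable relation.

Let $R$ be an ergodic nonsingular countable equivalence relation, and let $L(R)$ be its factor. An \emph{extension} of $R$ is a class-bijective lift of $R$ to a bundle of probability spaces which preserves the measures on the fibres. It is \emph{flow-preserving} if its Maharam extension has no invariant functions besides those coming from $R$ (see Section~\ref{sec:prelim}). Such an extension is ergodic and has the same type and the same associated flow as $R$. Two factors are \emph{stably isomorphic} if they become isomorphic after tensoring with $B(\ell^2)$.

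The probability measure preserving (pmp) case is well understood. Hjorth \cite{Hj05} obtained a converse to Dye's theorem using groups with property (T). Gaboriau--Popa \cite{GP} and Ioana \cite{Io11} constructed uncountably many orbit inequivalent actions of free groups and of groups containing them. Epstein \cite{Ep} combined this with the theorem of Gaboriau--Lyons \cite{GL} to treat all non-amenable countable groups, and non-classifiability by countable structures followed in \cite{IKT}. Bowen, Hoff and Ioana \cite[Theorems B and D]{BHI} proved that a non-amenable ergodic pmp relation has uncountably many ergodic extensions whose factors are not stably isomorphic. They deduced the analogous statement for actions of \emph{unimodular} locally compact groups. Gardella and Lupini \cite{GaL} showed, under the same hypotheses, that the isomorphism relations involved are not Borel. All of these proofs use an invariant measure. In type $III$, non-classification is known for factors in general \cite{ST} and for free Araki--Woods factors \cite{STV}, but there neither the relation nor the acting group is prescribed.

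We settle the problem for all nonsingular relations.

\begin{theorem}\label{t:intro}
Let $R$ be an ergodic nonsingular countable Borel equivalence relation. The following are equivalent.
\begin{enumerate}
\item $R$ is amenable.
\item Every flow-preserving extension of $R$ is isomorphic to $R$.
\item The factors of the flow-preserving extensions of $R$ fall into fewer than continuum many stable isomorphism classes.
\end{enumerate}
If $R$ is non-amenable, its flow-preserving extensions are not classifiable by countable structures, either up to isomorphism or up to (stable) isomorphism of their factors.
\end{theorem}

\noindent See Theorem~\ref{t:main} for the precise form of the last assertion. We do not prove a type $III$ analogue of the non-Borelness theorem of \cite{GaL}.

We follow the general plan of \cite{Io11,Ep,BHI}: find a free group inside an extension, co-induce actions of that group, and tell the results apart by a separability argument. Each step meets an obstacle in type $III$. First, there is no theory of cost, and a free action of a free group may be amenable. We obtain a non-amenable forest from a truncated random walk and a weighted degree count. Second, there is no trace, so relative property (T) has no almost invariant vectors to act on. We run Burger's argument \cite{Bu} fibrewise over a non-amenable base instead. Third, the isomorphisms that come out preserve only a measure class, so the invariants drawn from Koopman representations in the pmp proofs do not transfer. We replace them by a Baire category argument on a part of the Maharam extension of finite measure.

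In Section~\ref{sec:groups} we turn to group actions and prove the following (see Theorems~\ref{t:countable} and~\ref{t:lc}).

\begin{theorem}\label{t:introgroups}
\begin{enumerate}
\item Let $G$ be a non-amenable countable group, and let $\Phi$ be an ergodic flow other than the translation flow on $\R$. Then $G$ has continuum many free ergodic type $III$ actions with associated flow $\Phi$ whose crossed products are pairwise non-isomorphic.
\item Every non-amenable locally compact second countable group, unimodular or not, has continuum many free ergodic pmp actions whose crossed products are pairwise non-isomorphic and have the same flow of weights.
\end{enumerate}
\end{theorem}

\subsection{Nonsingular equivalence relations}\label{sec:prelim}

We recall the background we need from \cite{FM,KM}. All spaces are standard, all sets and maps are Borel, and invariant null sets are discarded freely. A countable Borel equivalence relation $R$ on a probability space $(X,\mu)$ is \emph{nonsingular} if the saturation of every null set is null. Its logarithmic Radon--Nikodym cocycle $c:R\to\R$ is characterized by the mass transport formula
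\begin{equation}\label{e:mtp}
\int\sum_{y\in[x]_R}H(x,y)\,d\mu(x)=\int\sum_{y\in[x]_R}H(y,x)\,e^{c(x,y)}\,d\mu(x),\qquad H\ge0 .
\end{equation}
The \emph{Maharam extension} $\widetilde R$ is the relation on $X\times\R$ given by $(x,s)\sim(y,s-c(x,y))$ for $(x,y)\in R$. It preserves the measure $e^s\,d\mu\,ds$. The \emph{associated flow} is the action of $\R$, by translation in $s$, on the $\widetilde R$-invariant functions.

\begin{defn}
An extension of $R$ is a nonsingular relation $R_1$ on $(Z,\zeta)$ together with a map $\pi:Z\to X$ such that $\pi_*\zeta=\mu$, each $R_1$-class is mapped bijectively onto an $R$-class, and the cocycle of $R_1$ is $c\circ(\pi\times\pi)$. It is flow-preserving if every $\widetilde R_1$-invariant function on $Z\times\R$ is lifted from $X\times\R$.
\end{defn}

We call $R$ \emph{conservative} if no non-null set meets every class in a finite set. In that case, for every set $B$, the class of almost every point of $B$ meets $B$ in an infinite set. By Hopf's criterion, $R$ is conservative on the set where $\sum_{y\in[x]}e^{c(x,y)}=\infty$, and it has a transversal on the complement.

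The relation $R$ is \emph{amenable} if there are probability measures $\lambda^n_x$ on $[x]$, Borel in $x$, with $\|\lambda^n_x-\lambda^n_y\|_1\to0$ for almost all $(x,y)\in R$. Amenability passes to subrelations, restrictions, extensions and increasing unions.

\begin{theorem}[Dye, Krieger, Connes--Feldman--Weiss; see \cite{Kr,CFW}]\label{t:krieger}
A nonsingular relation is amenable if and only if it is an increasing union of finite subrelations. Two ergodic amenable relations with the same type and conjugate associated flows are isomorphic. Every ergodic flow other than the translation flow on $\R$ is associated with an ergodic transformation of type $III$.
\end{theorem}

The von Neumann algebra $L(R)$ contains $L^\infty(X)$ as a Cartan subalgebra. If $R$ is ergodic, then $L(R)$ is a factor whose flow of weights is the associated flow. An isomorphism between two such algebras which matches the Cartan subalgebras induces an isomorphism of the relations \cite{FM}.

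\section{Conditions for preserving the flow}

All our extensions come from Epstein's co-induction \cite{Ep}. In this section we give a condition under which it preserves the flow. We begin with Maharam's recurrence theorem \cite{Ma}, and include a proof for relations.

\begin{lemma}\label{l:maharam}
If $R$ is conservative, then so is $\widetilde R$.
\end{lemma}

\begin{proof}
The largest $\widetilde R$-invariant set admitting a transversal is invariant under translation in $s$. It therefore has the form $X_0\times\R$ with $X_0$ invariant. The set $X\times(-\infty,0]$ has finite invariant measure, so it meets almost every class in $X_0\times\R$ in a finite set. Thus $\{y\in[x]:c(x,y)\ge s\}$ is finite for almost all $(x,s)\in X_0\times\R$. Hence $c(x,\cdot)$ attains its maximum on a finite nonempty set, which depends only on $[x]$. Since $R$ is conservative, $X_0$ is null.
\end{proof}

Let $A\subset X$, let $S$ be a subrelation of $R|_A$, let $\rho:S\to\Gamma$ be a cocycle into a countable group, and let $(Y,\nu)$ be a pmp $\Gamma$-space. Let $Z$ be the set of pairs $(x,\eta)$, where $x\in X$ and $\eta:[x]_R\cap A\to Y$ satisfies
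\[
\eta(y')=\rho(y',y)\,\eta(y)\qquad\text{for all }(y,y')\in S .
\]
Given $x$, we take the restrictions of $\eta$ to the different $S$-classes to be independent, with each $\eta(y)$ of law $\nu$. The relation $(x,\eta)\sim(y,\eta)$, for $y\in[x]_R$, is the \emph{co-induced extension} of $R$. When $A=X$ and $S$ is equality, it is the \emph{Bernoulli extension} with base $Y$.

\begin{cond}\label{c:spread}
There is no non-null set $U\subset A\times\R$ whose intersection with each $\widetilde R$-class is contained in finitely many $\widetilde S$-classes.
\end{cond}

\begin{lemma}\label{l:flow}
Under Condition~\ref{c:spread}, the co-induced extension is flow-preserving. In particular, the Bernoulli extensions of a conservative relation are flow-preserving.
\end{lemma}

\begin{proof}
Let $h$ be a bounded invariant function on $Z\times\R$. The fibre of $Z$ over $x$ is a product of probability spaces $Y_C$, indexed by the $S$-classes $C\subset[x]_R$. Its $L^2$-space is the orthogonal sum of the spaces $\bigotimes_{C\in J}(L^2(Y_C)\ominus\mathbb C)$, where $J$ runs over the finite sets of such classes. Let $h^J_{x,s}$ be the components of $h(x,\cdot,s)$. The numbers $\|h^J_{x,s}\|^2$ are summable in $J$, and they depend only on the $\widetilde R$-class of $(x,s)$.

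Let $N$ be the invariant set of those $(x,s)$ for which $h(x,\cdot,s)$ is not essentially constant. On $N$, the maximum of $\|h^J_{x,s}\|$ over $J\neq\emptyset$ is positive and is attained by finitely many $J$. Let $U$ consist of the points $(x,s)\in N$ such that $x\in A$ and $[x]_S$ belongs to one of these $J$. By Condition~\ref{c:spread}, $U$ is null. It meets every class in $N$, so $N$ is null as well. The last assertion follows from Lemma~\ref{l:maharam}.
\end{proof}

\section{Truncation and random forests}\label{sec:forest}

From now until the end of the proof of Theorem~\ref{t:main}, $R$ is ergodic and non-amenable. In particular, it is conservative. In this section we build a non-amenable forest in its Bernoulli extension. For pmp relations this goes back to \cite{GL,BHI}. Counting paths by means of an operator norm, and passing to a power of a random walk to make that norm small, are ideas from \cite{BS,PSN}; see also \cite{Th}. Related results for nonunimodular transitive graphs and for nonsingular graphs are in \cite{TT,CTT}. We shall not need the forest to be ergodic.

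The first lemma is due to Kaimanovich \cite{Ka}. On a class $[x]$ we use the weights $\wt(u)=e^{c(x,u)}$. Changing $x$ multiplies them by a constant.

\begin{lemma}\label{l:cheeger}
There are a non-null set $X_1$, a graph $\cG\subset R$ on $X_1$, and constants $d\ge1$ and $h>0$ with the following properties. The degrees of $\cG$ are at most $d$, we have $|c|\le d$ on its edges, and every finite set $U\subset X_1$ contained in one class satisfies
\begin{equation}\label{e:cheeger}
\sum_{u\in U}\wt(u)\,\#\{v\in X_1\setminus U:(u,v)\in\cG\}\ \ge\ h\sum_{u\in U}\wt(u).
\end{equation}
\end{lemma}

\begin{proof}
The relation $R$ is an increasing union of relations generated by graphs with bounded degrees and bounded cocycle. One of these graphs, say $\cG$ with bound $d$, generates a non-amenable relation. Suppose that no restriction of $\cG$ to a non-null set satisfies \eqref{e:cheeger} for any $h>0$.

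Fix $h$. The finite subsets of classes split into countably many Borel families of pairwise disjoint sets \cite[Lemma 7.3]{KM}. So every non-null $X_1$ contains a disjoint family of sets violating \eqref{e:cheeger} whose union is non-null. Starting from $X$, remove such a family and repeat with what remains. After a countable ordinal number of steps, $X$ has been partitioned into finite pieces, up to a null set.

Let $n(x)$ count the neighbours of $x$ which lie outside its piece and were not removed before $x$. By \eqref{e:mtp}, the integral of $n$ equals the integral of its weighted averages over the pieces. Hence $\int n\,d\mu\le h$. An edge between different pieces is counted by $n$ at one of its ends at least. By \eqref{e:mtp} again, the ends of such edges form a set of measure at most $h(1+e^d)$.

Let $E_k$ be the finite relation obtained for $h=2^{-k}$. By the Borel--Cantelli lemma, the amenable relation $\bigcup_n\bigcap_{k\ge n}E_k$ contains $\cG$ almost everywhere. This is a contradiction.
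\end{proof}

For a symmetric kernel $p:R\to[0,\infty)$, let $\|p\|$ be the essential supremum of its operator norms on the \emph{unweighted} spaces $\ell^2([x])$. Define its \emph{truncated degree} by
\[
\deg(p)=\int\sum_{y\in[x]}p(x,y)\min\{1,e^{c(x,y)}\}\,d\mu(x).
\]
The next lemma shows that the degree can be large while the norm is small.

\begin{lemma}\label{l:kernel}
There is a symmetric kernel $p$, vanishing on the diagonal and with finitely many nonzero entries in each row, such that $\|p\|\le1/2$ and $\deg(p)\ge3$.
\end{lemma}

\begin{proof}
Take $X_1$ and $\cG$ from Lemma~\ref{l:cheeger}. Define a Markov kernel on $X_1$ by putting $P(x,y)=\min\{1,e^{c(x,y)}\}/2d$ on the edges and leaving the remaining mass at $x$. Then $P(x,y)=e^{c(x,y)}P(y,x)$ and $P(x,x)\ge1/2$. By \eqref{e:cheeger}, the edge expansion of this reversible chain is at least $he^{-d}/2d$. Cheeger's inequality \cite[Theorem 6.7]{LP} gives a constant $\lambda\in(0,1)$ which bounds the norm of $P$ on every $\ell^2([x]\cap X_1,\wt)$.

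Let $(x_n)_{n\in\Z}$ be the stationary chain whose marginal is the normalized restriction of $\mu$. By Birkhoff's theorem, the bounded variables $c(x_0,x_n)/n$ and $c(x_{-n},x_0)/n$ converge almost surely to the same limit $\Lambda$. Given $x_0$, the two halves of the chain are independent and identically distributed. The same is therefore true of $\Lambda$ and $-\Lambda$, which forces $\Lambda=0$. Thus $\mathbb E|c(x_0,x_n)|=o(n)$.

For distinct equivalent $x,y\in X_1$, put
\[
p_n(x,y)=\min\{P^n(x,y),P^n(y,x)\}=P^n(x,y)\min\{1,e^{-c(x,y)}\},
\]
and let $p_n=0$ elsewhere. This kernel is dominated by $P^n(x,y)e^{-c(x,y)/2}$, which acts on the unweighted space as $P^n$ acts on the weighted one. Hence $\|p_n\|\le\lambda^n$. Since $P^n(x,x)\le\lambda^n$, Jensen's inequality gives
\[
\deg(p_n)\ge\mu(X_1)\big(\mathbb E\,e^{-|c(x_0,x_n)|}-\lambda^n\big)\ge\mu(X_1)\big(e^{-o(n)}-\lambda^n\big).
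\]
Take $p=p_n/(2\lambda^n)$ with $n$ large.
\end{proof}

If $x$ and $y$ lie in the same tree of an oriented forest, let $\ell(x,y)$ be the number of forward edges minus the number of backward edges on the path from $x$ to $y$. We can now prove the main theorem of this section.

\begin{theorem}\label{t:forest}
Let $R'$, on the space $\Omega$, be the Bernoulli extension of $R$ with base $[0,1]$. There are a non-null set $A\subset\Omega$ and a locally finite oriented forest $\cF\subset R'$ on $A$, generating a relation $S$, such that:
\begin{enumerate}
\item[(a)] $S$ is non-amenable;
\item[(b)] $R'$ and $S$ satisfy Condition~\ref{c:spread};
\item[(c)] every non-null subset of $A\times\R$ contains $\widetilde S$-equivalent points $(x,s)$ and $(y,s')$ with $\ell(x,y)\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $p$ from Lemma~\ref{l:kernel}. By splitting each label into countably many, we can attach independent uniform variables to the unordered pairs in each class, in a way that does not depend on the base point. Use them to declare each pair $\{x,y\}$ \emph{open} with probability $p(x,y)$, and to orient it by an independent fair coin. Let $\cF$ consist of the open edges which lie on no cycle of open edges. This is a locally finite oriented forest on $\Omega$. Let $A$ be the union of its trees of infinite total weight, and let $S$ be the relation it generates on $A$.

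(a) The probability that $\{x,y\}$ is open and lies on an open cycle is at most $p(x,y)\sum_{k\ge2}p^k(y,x)$, where $p^k$ denotes the operator power. The sum of these bounds over $y$ is $\sum_{k\ge3}p^k(x,x)\le1/4$. Hence $\deg(\mathbf 1_\cF)\ge 3-1/4>2$.

On the other hand, consider a forest with finite trees, and direct its edges towards a root chosen in each tree. Every point has at most one outgoing edge, so the outgoing edges contribute at most $1$ to the truncated degree. By \eqref{e:mtp} and the identity $e^c\min\{1,e^{-c}\}=\min\{1,e^c\}$, the incoming edges contribute the same amount. By monotone convergence, a forest generating an amenable relation has truncated degree at most $2$. So $\cF$ generates a non-amenable relation. That relation has a transversal off $A$, so $A$ is non-null and $S$ is non-amenable.

(b) Let $U\subset A\times\R$ be non-null. For some $\alpha>0$, the set $B$ of points $(x,s)\in X\times\R$ over which $U$ has conditional probability at least $\alpha$ is non-null. By Lemma~\ref{l:maharam}, the $\widetilde R$-class of almost every $(x,s)\in B$ meets $B$ in an infinite set.

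The probability that $y$ and $y'$ are joined by an open path is at most $\sum_kp^k(y,y')$, and this is square summable in $y'$. We can therefore choose points $(y_j,s_j)\in B$, $j\ge1$, in the class of $(x,s)$ so that, with probability at least $1-\alpha/2$, no two of the $y_j$ are joined. By Fatou's lemma, with probability at least $\alpha$ infinitely many of the corresponding points of $\Omega\times\R$ lie in $U$. So with positive probability $U$ meets infinitely many $\widetilde S$-classes within one $\widetilde{R'}$-class.

(c) Suppose that a non-null set $U$ contains no such pair. Consider the quotient of $A$ which remembers only the base point in $X$ and the unoriented open edges. The trees are determined by these data and have infinite weight, so they define a conservative relation on the quotient. For some $\alpha>0$, the set $B$ of points of its Maharam extension over which $U$ has conditional probability at least $\alpha$ is non-null. By Lemma~\ref{l:maharam}, the class of almost every point of $B$ meets $B$ in an infinite set.

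Fix $k\ge2/\alpha$. Between two points at distance $n$ in a tree, $\ell$ is a sum of $n$ independent signs. Since the trees are locally finite, we can choose $k$ equivalent points of $B$ so far apart that, between any two of them, $\ell$ vanishes with probability at most $k^{-2}$. The $k$ events that these points lift into $U$ have probabilities at least $\alpha$, and their pairwise intersections have probabilities at most $k^{-2}$. Their union then has probability at least $k\alpha-1/2>1$, which is absurd.
\end{proof}

\section{Extensions of non-amenable relations}

Let $\Z_2$ be the group of $2$-adic integers, and let $\T=\R/\Z$. Our parameter space is the separable Banach space $\cP$ of continuous functions $f:\Z_2\to\R$ of Haar mean zero. The following is the main result of the paper.

\begin{theorem}\label{t:main}
Let $R$ be ergodic, nonsingular and non-amenable. There is a Borel family $(R_f)_{f\in\cP}$ of flow-preserving extensions of $R$ with the following properties.
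\begin{enumerate}
\item For every factor $M$, the set of $f$ for which $L(R_f)$ is stably isomorphic to $M$ is meagre.
\item There is a Cantor set of parameters whose factors are pairwise not stably isomorphic.
\item Let $f\mapsto\mathfrak S_f$ be a Baire measurable assignment of countable structures such that $\mathfrak S_f\cong\mathfrak S_{f'}$ whenever $R_f$ and $R_{f'}$ are isomorphic as extensions of $R$. Then the isomorphism class of $\mathfrak S_f$ is constant on a comeagre set. In particular, it does not determine the stable isomorphism class of $L(R_f)$.
\end{enumerate}
\end{theorem}

\subsection{Construction of the extensions}

Let $\F<SL_2(\Z)$ be the free group generated by
\[
a=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\2&1\end{pmatrix},
\]
and let $\varphi:\F\to\Z$ be the homomorphism with $\varphi(a)=1$ and $\varphi(b)=0$. We keep the notation of Theorem~\ref{t:forest}. We first enlarge the forest to a free action of $\F$, by a device from the theory of treeable relations (compare \cite{JKL,Po}).

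Partition the oriented edges of $\cF$ into graphs of bijections $\gamma_k:A_k\to B_k$, $k\ge1$, between subsets of $A$. For $x\in A$, let $W_x$ be the infinite set of reduced words in $\F$ which have no suffix $ab^k$ with $x\in A_k$ and no suffix $a^{-1}b^k$ with $x\in B_k$. Put
\[
X^\sharp=\{(x,w):x\in A,\ w\in W_x\}.
\]
Give $X^\sharp$ a probability measure $\mu^\sharp$ equivalent to the product of the measure on $A$ with counting measure. For $g\in\{a^{\pm1},b^{\pm1}\}$, set $g(x,w)=(x,gw)$ if $gw\in W_x$. In the remaining cases, set
\[
a(x,b^k)=(\gamma_kx,b^k)\quad(x\in A_k),\qquad a^{-1}(x,b^k)=(\gamma_k^{-1}x,b^k)\quad(x\in B_k).
\]
This defines a nonsingular action of $\F$. Its Schreier graph is obtained from $\cF$ by replacing each vertex $x$ with the tree $W_x$. It is thus a forest, and the action is free. The restriction of the orbit relation to $A\times\{e\}$ is $S$. Define a cocycle $\rho:S\to\F$ by $\rho(y,x)(x,e)=(y,e)$. Since $\rho(\gamma_kx,x)=b^{-k}ab^k$, we have
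\begin{equation}\label{e:length}
\varphi(\rho(y,x))=\ell(x,y).
\end{equation}

For $f\in\cP$, define a skew product on $\Z_2\times\T$ by $T_f(t,r)=(t+1,r+f(t))$. Skew products over rotations were used for non-classification by Hjorth \cite{Hj01}. We write
\[
T_f^k(t,r)=(t+k,\ r+f^{(k)}(t)),
\]
where $f^{(k)}(t)=\sum_{0\le i<k}f(t+i)$ and $f^{(-k)}(t)=-f^{(k)}(t-k)$ for $k\ge0$. Let $Y_f=\T^2\times\Z_2\times\T$, with Haar measure and with the action
\[
g(\theta,t,r)=\big(g\theta,\ T_f^{\varphi(g)}(t,r)\big).
\]
Let $R_f$ be the extension of $R'$ co-induced from $(A,S,\rho,Y_f)$. The construction is Borel in $f$. By Theorem~\ref{t:forest}(b) and two applications of Lemma~\ref{l:flow}, $R_f$ is a flow-preserving extension of $R$.

It is convenient to stabilize. Let $Z_f^\sharp$ be the space of triples $(x,\eta,w)$ with $(x,w)\in X^\sharp$ and $\eta$ in the co-induced fibre over $x$. Give it the measure $\zeta$ determined by $\mu^\sharp$ and the fibre measures. Let $R_f^\sharp$ be the relation $R_f$ in the coordinates $(x,\eta)$, with $w$ ignored. As $R_f$ is ergodic,
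\[
M_f:=L(R_f^\sharp)\cong L(R_f)\mathbin{\bar\otimes}B(\ell^2).
\]
The group $\F$ acts on $Z_f^\sharp$ through $(x,w)$, leaving $\eta$ unchanged. This action has its orbits in $R_f^\sharp$, and it preserves the fibre measures over $X^\sharp$. The formula
\[
(\theta,t,r)(x,\eta,w)=w\,\eta(x)
\]
defines an $\F$-equivariant map $Z_f^\sharp\to Y_f$. Indeed, if $g(x,w)=(x',w')$, then $gw=w'\rho(x',x)$.

\begin{lemma}\label{l:sep}
The map $\theta:Z_f^\sharp\to\T^2$ is injective on almost every $R_f^\sharp$-class.
\end{lemma}

\begin{proof}
At points in different $\F$-orbits, the values of $\theta$ are independent and uniform. At distinct points of one orbit they are $\theta$ and $g\theta$ with $g\ne e$, and $g$ fixes only a null subset of $\T^2$.
\end{proof}

\subsection{Rigidity in the von Neumann algebra}

Let $\cA=L^\infty(Z_f^\sharp)\subset M_f$. Let $u_g\in M_f$, $g\in\F$, be the canonical unitaries, so that $u_ghu_g^*=h\circ g^{-1}$ for $h\in\cA$. For $k\in\Z^2$, put $v_k=e^{2\pi i\langle k,\theta\rangle}\in\cA$. If an element of $M_f$ commutes with every $v_k$, its matrix entries vanish at the pairs $(z,z')$ with $\theta(z)\ne\theta(z')$. By Lemma~\ref{l:sep},
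\begin{equation}\label{e:commutant}
\{v_k:k\in\Z^2\}'\cap M_f=\cA .
\end{equation}

We use the standard form $L^2(M_f)$ \cite{Ha}, viewed as a bimodule. Let $\xi$ be the positive unit vector of the state $\zeta\circ E_\cA$, where $E_\cA$ is the conditional expectation. Then
\begin{equation}\label{e:xi}
h\xi=\xi h\quad(h\in\cA),\qquad u_g\xi u_g^*=D_g^{1/2}\xi,\qquad\text{where }D_g=\frac{dg_*\mu^\sharp}{d\mu^\sharp}.
\end{equation}
The vector $\xi$ need not be central. What we shall use is that $D_g$ is a function on $X^\sharp$.

\begin{defn}\label{d:visible}
We say that $f'\in\cP$ is visible from $f$ if there are a non-null set $V\subset Z_f^\sharp$ and a map $(\bar t,\bar r):V\to\Z_2\times\T$ such that $\bar t_*(\zeta|_V)$ is absolutely continuous with respect to Haar measure and
\[
(\bar t,\bar r)(gz)=T_{f'}^{\varphi(g)}\big((\bar t,\bar r)(z)\big)\qquad\text{whenever }g\in\F\text{ and }z,gz\in V .
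\]
\end{defn}

The next proposition replaces relative property (T). Its proof adapts Burger's argument \cite{Bu}. The use of the amenability of the action on the projective line, played against the non-amenability of a relation, comes from Ioana's work \cite{Io10} in the pmp setting.

\begin{prop}\label{p:rigid}
There is $\delta>0$ with the following property. Suppose that $M_f$ and $M_{f'}$ have been identified by an isomorphism, and mark the objects attached to $f'$ with primes. If
\begin{equation}\label{e:close}
\|(u_g-u'_g)\xi\|<\delta\quad(g=a,b),\qquad\|(v_k-v'_k)\xi\|<\delta\quad(k=(1,0),(0,1)),
\end{equation}
then $f'$ is visible from $f$.
\end{prop}

\begin{proof}
There is $\epsilon_0>0$ such that no map $m:X^\sharp\to\Prob(\F)$ satisfies
\begin{equation}\label{e:reiter}
\int\|m_{gx}-g\,m_x\|_1\,d\mu^\sharp(x)<\epsilon_0\qquad(g=a,b).
\end{equation}
Otherwise we could find maps $m^n$ with $\|m^n_{gx}-g\,m^n_x\|_1\to0$ almost everywhere, first for $g=a,b$ and then for all $g$. The measures $\lambda^n_x(g^{-1}x)=m^n_x(g)$ would show that the orbit relation is amenable. So $S$ would be amenable, contrary to Theorem~\ref{t:forest}(a).

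The discrete subgroup $\F$ of $SL_2(\R)$ acts topologically amenably on the projective line \cite[Theorem 5.4.1]{BO}. Hence there is a map $\beta:\R^2\setminus\{0\}\to\Prob(\F)$ with $\|\beta(gv)-g\beta(v)\|_1<\epsilon_0/2$ for all $v$ and for $g=a,b$. Choose $\delta$ with $2\delta+4\delta^2<\epsilon_0/2$.

Write $M=M_f=M_{f'}$. On $L^2(M)$ consider the unitaries
\[
U_g\omega=u_g\,\omega\,u_g'^*,\qquad V_k\omega=v_k\,\omega\,v_k'^* .
\]
The representation $(V_k)$ of $\Z^2$ commutes with left multiplication by $L^\infty(X^\sharp)\subset\cA$. Let $\mathsf E$ be their joint spectral measure on $X^\sharp\times\T^2$. Both $\theta$ and $\theta'$ are equivariant, so $U_g\mathsf E(B)U_g^*=\mathsf E(gB)$ for the diagonal action of $\F$. The probability measure $\sigma=\langle\mathsf E(\cdot)\xi,\xi\rangle$ has first marginal $\mu^\sharp$. Let $(\sigma_x)_{x\in X^\sharp}$ be its disintegration.

The spectral measures of the unit vectors $U_g\xi$ and $D_g^{1/2}\xi$ are $g_*\sigma$ and $D_g\sigma$. By \eqref{e:xi}, the distance between these vectors is $\|\xi(u_g'-u_g)^*\|=\|(u_g'-u_g)\xi\|$. It follows that, in total variation,
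\begin{equation}\label{e:tv}
\int\|g_*\sigma_x-\sigma_{gx}\|\,d\mu^\sharp(x)=\|g_*\sigma-D_g\sigma\|\le2\delta\qquad(g=a,b).
\end{equation}
In the same way, $\|V_k\xi-\xi\|<\delta$ for $k=(1,0),(0,1)$. Identify $\T^2$ with $[-\frac12,\frac12)^2$, and let $O=(-\frac16,\frac16)^2$. Outside $O$, one of these two values of $k$ has $|e^{2\pi i\langle k,\theta\rangle}-1|\ge1$. Therefore
\begin{equation}\label{e:conc}
\sigma\big(X^\sharp\times(\T^2\setminus O)\big)\le2\delta^2 .
\end{equation}
On $O$, the actions of $a$ and $b$ on the torus agree with their linear actions.

Suppose that $\sigma(X^\sharp\times\{0\})=0$. Then $m_x=\int\beta\,d\sigma_x$ is a probability measure on $\F$. By \eqref{e:tv} and \eqref{e:conc}, the integrals in \eqref{e:reiter} are at most $2\delta+\epsilon_0/2+4\delta^2<\epsilon_0$, a contradiction. So $\mathsf E(X^\sharp\times\{0\})\ne0$, and some nonzero $\omega\in L^2(M)$ is fixed by every $V_k$.

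Let $\omega=y|\omega|$ be its polar decomposition, where $y\in M$ is a nonzero partial isometry. By uniqueness of the decomposition, $v_ky=yv'_k$ for all $k$. Now \eqref{e:commutant} shows that $q=yy^*$ lies in $\cA$, that $q'=y^*y$ lies in $\cA'=L^\infty(Z_{f'}^\sharp)$, and that $y\cA'y^*=\cA q$. Write $q=\mathbf 1_V$ and $q'=\mathbf 1_{V'}$. Conjugation by $y$ then induces a nonsingular isomorphism $\Theta:V\to V'$ from $R_f^\sharp|_V$ onto $R_{f'}^\sharp|_{V'}$, with $\theta'\circ\Theta=\theta$.

If $z$ and $gz$ lie in $V$, then $\Theta(gz)$ and $g\Theta(z)$ belong to the same class, and $\theta'$ takes the value $g\theta(z)$ at both. By Lemma~\ref{l:sep} they coincide. Thus $(\bar t,\bar r)=(t',r')\circ\Theta$ satisfies Definition~\ref{d:visible}.
\end{proof}

\subsection{A category argument on the Maharam extension}

Fix $f\in\cP$. We shall show that few parameters are visible from $f$. To recover an invariant measure, we pass to the Maharam extension and cut it down to finite measure; compare \cite[Section 3]{MRS}, where this reduction is used for stable random fields. The group $\F$ acts on $Z_f^\sharp\times\R$ preserving $e^s\,d\zeta\,ds$. Let $\hat m$ be the restriction of this measure to $\hat Z=Z_f^\sharp\times(-\infty,0]$. It is a probability measure.

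\begin{lemma}\label{l:returns}
There are $\hat m$-preserving involutions $\tau_n(z)=g_n(z)z$ of $\hat Z$, with $g_n(z)\in\F$, such that:
\begin{enumerate}
\item $h\circ\tau_n\to h$ in $L^2(\hat m)$ for every $h\in L^2(\hat m)$;
\item $\varphi_n:=\varphi\circ g_n$ is almost everywhere a nonzero multiple of $2^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that every non-null $B\subset Z_f^\sharp\times\R$ contains points $z$ and $gz$ with $\varphi(g)\ne0$. After shrinking $B$ and translating it by an element of $\F$, we may assume that $w=e$ on $B$. Suppose that $B$ contains no such pair. For some $\alpha>0$, the set $U$ of points $(x,s)\in A\times\R$ whose section $\{\eta:(x,\eta,e,s)\in B\}$ has measure at least $\alpha$ is non-null. By \eqref{e:length}, the sections over two $\widetilde S$-equivalent points with $\ell\ne0$ are disjoint. So $\ell(x,\cdot)$ takes at most $1/\alpha$ values on the intersection of $U$ with the class of $(x,s)$. The points of $U$ at which it is smallest form a non-null set, and $\ell$ vanishes between any two equivalent points of this set. This contradicts Theorem~\ref{t:forest}(c) and proves the claim.

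By the claim and an exhaustion argument, every non-null $B\subset\hat Z$ carries an involution $z\mapsto g(z)z$ with $\varphi(g(z))\neq0$ almost everywhere. Such an involution preserves $\hat m$. Choose increasing finite partitions $\mathcal Q_n$ of $\hat Z$ which generate the Borel sets, with $t$ constant modulo $2^n$ on each atom of $\mathcal Q_n$. Let $\tau_n$ be such an involution on each atom. Then
\[
\|h\circ\tau_n-h\|_2\le2\,\|h-\mathbb E(h\mid\mathcal Q_n)\|_2\to0 .
\]
Finally, $t(gz)=t(z)+\varphi(g)$, so $2^n$ divides $\varphi_n$.
\end{proof}

\begin{prop}\label{p:meagre}
The set of parameters visible from $f$ is meagre in $\cP$.
\end{prop}

\begin{proof}
Write $\|\cdot\|_\T$ for the distance to the nearest integer. For $j,N\ge1$, put $\epsilon=1/(100j)$. Let $\cN_{j,N}$ be the set of $f'\in\cP$ for which there are a set $B\subset\hat Z$ and a map $\bar t:B\to\Z_2$ with
\begin{equation}\label{e:admissible}
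\hat m(B)\ge1/j,\qquad\bar t_*(\hat m|_B)\le j\cdot\mathrm{Haar},
\end{equation}
and
\begin{equation}\label{e:small}
\hat m\big\{z\in B:\ \|f'^{(\varphi_n(z))}(\bar t(z))\|_\T>\epsilon\big\}\le\frac1{2j}\qquad\text{for all }n\ge N .
\end{equation}

Suppose that $f'$ is visible from $f$, and regard $\bar t$ and $\bar r$ as functions on $\hat V=V\times(-\infty,0]$. If $z$ and $\tau_nz$ lie in $\hat V$, then
\[
\bar r(\tau_nz)-\bar r(z)=f'^{(\varphi_n(z))}(\bar t(z))\pmod 1 .
\]
Lemma~\ref{l:returns}(1), applied to $\mathbf 1_{\hat V}e^{2\pi i\bar r}$, shows that $\|f'^{(\varphi_n)}(\bar t\,)\|_\T\to0$ in measure on $\hat V$. By absolute continuity, some $B\subset\hat V$ satisfies \eqref{e:admissible} for some $j$. Hence $f'\in\cN_{j,N}$ for some $N$. It remains to prove that each $\cN_{j,N}$ is nowhere dense.

Let $\mathcal O\subset\cP$ be open and nonempty. Choose a locally constant $f_0$ and a number $\kappa_0>0$ such that $\mathcal O$ contains the ball of radius $2\kappa_0$ about $f_0$. Fix $n\ge N$ such that $f_0$ is $2^n$-periodic and $2^n\kappa_0\ge1$. Since $f_0$ has mean zero, Lemma~\ref{l:returns}(2) gives $f_0^{(\varphi_n)}=0$ and $|\varphi_n|\kappa_0\ge1$.

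If $k$ is an integer with $|k|\kappa_0\ge1$, the proportion of $\kappa\in[0,\kappa_0]$ with $\|k\kappa\|_\T\le2\epsilon$ is at most $8\epsilon$. By Fubini's theorem we can choose $\kappa\in[0,\kappa_0]$, and then $L\ge1$, with
\begin{equation}\label{e:exceptions}
\hat m\{\|\kappa\varphi_n\|_\T\le2\epsilon\}\le8\epsilon,\qquad\hat m\{|\varphi_n|>L\}\le\epsilon .
\end{equation}
Choose $d$ with $2Lj/2^d\le\epsilon$. Let $\chi(t)=(-1)^{t_d}$, where $t_d$ is the coefficient of $2^d$ in $t$. Then $\chi\in\cP$. Outside a set $E\subset\Z_2$ of Haar measure at most $2L/2^d$, we have $\chi^{(k)}(t)=\pm k$ for all $|k|\le L$.

Now let $f'$ be at distance less than $\min\{\kappa_0,\epsilon/L\}$ from $f_0+\kappa\chi$. Then $f'\in\mathcal O$. Let $(B,\bar t\,)$ be any pair satisfying \eqref{e:admissible}. Remove from $B$ the two sets in \eqref{e:exceptions} and the set $\{\bar t\in E\}$, whose measures add up to at most $10\epsilon$. At every remaining point,
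\[
\|f'^{(\varphi_n)}(\bar t\,)\|_\T\ge\|\kappa\varphi_n\|_\T-\epsilon>\epsilon .
\]
The remaining points have measure at least $1/j-10\epsilon>1/(2j)$, so \eqref{e:small} fails. Thus $\mathcal O$ contains a ball disjoint from $\cN_{j,N}$.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem~\ref{t:main}]
(1) Let $\mathcal C=\{f:M_f\cong M\mathbin{\bar\otimes}B(\ell^2)\}$, and fix an isomorphism for each $f\in\mathcal C$. Each $f\in\mathcal C$ then gives a quadruple of unitaries $(u_a,u_b,v_{(1,0)},v_{(0,1)})$ in one von Neumann algebra with separable predual. The space of such quadruples is separable and metrizable in the strong topology. The inequalities \eqref{e:close} define an open neighbourhood of the quadruple of $f$. By the Lindel\"of property, countably many of these neighbourhoods cover the quadruples of all members of $\mathcal C$. By Proposition~\ref{p:rigid}, every member of $\mathcal C$ is visible from one of countably many parameters. So $\mathcal C$ is meagre by Proposition~\ref{p:meagre}.

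(2) The field $f\mapsto M_f$ is Borel, so the relation $M_f\cong M_{f'}$ is analytic \cite{Ef}. By (1) and the Kuratowski--Ulam theorem, it is meagre in $\cP\times\cP$. Mycielski's theorem \cite[Theorem 19.1]{Ke} gives a Cantor set of pairwise inequivalent parameters.

(3) The Polish group $C(\Z_2,\R)$ acts continuously on $\cP$ by $h\cdot f=f+h(\cdot+1)-h$. The map $(\theta,t,r)\mapsto(\theta,t,r+h(t))$ conjugates $Y_f$ to $Y_{h\cdot f}$. Hence $R_f$ and $R_{h\cdot f}$ are isomorphic extensions of $R$.

The orbits are the cosets of a linear subspace which contains all locally constant elements of $\cP$, so they are dense. They are meagre by (1). Two points of one orbit which lie in a ball are joined by a segment inside that ball and that orbit, and the segment can be traversed by arbitrarily small group elements. So all local orbits are somewhere dense, and the action is turbulent. Hjorth's theorem \cite[Theorem 3.18]{Hj00} states that, for a turbulent action, a Baire measurable assignment of countable structures whose isomorphism class is constant on orbits has constant isomorphism class on a comeagre set. This gives the first assertion, and the second follows from (1).
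\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:intro}]
If $R$ is amenable, a flow-preserving extension is ergodic and amenable, and it has the type and the flow of $R$. So (1) implies (2) by Theorem~\ref{t:krieger}. Clearly (2) implies (3). The implication from (3) to (1), and the final assertion, are contained in Theorem~\ref{t:main}.
\end{proof}

\section{Actions of countable and locally compact groups}\label{sec:groups}

We apply Theorem~\ref{t:main} in two ways. Let us call a Borel family of free ergodic actions indexed by $\cP$ \emph{unclassifiable} if its crossed products satisfy (1)--(3) of Theorem~\ref{t:main}, with conjugacy of actions in place of isomorphism of extensions.

\subsection{Countable groups and prescribed flows}

Suppose that $R$ is the orbit relation of a free action of a countable group $G$. The action lifts uniquely to any extension of $R$, and the lifted action is free and generates the extension. So every free ergodic non-amenable action of $G$ has an unclassifiable family of flow-preserving extensions.

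\begin{theorem}\label{t:countable}
Let $G$ be a non-amenable countable group, and let $\Phi$ be an ergodic flow other than the translation flow on $\R$. Then $G$ has an unclassifiable family of free ergodic type $III$ actions with associated flow $\Phi$.
\end{theorem}

\begin{proof}
It suffices to find one free ergodic non-amenable action with flow $\Phi$. By \cite[Theorem 1]{GL}, there are free ergodic pmp actions of $G$ and of $\F$ on a space $X_0$ such that every $\F$-orbit lies in a $G$-orbit. By \cite{MT}, the action of $\F$ may be replaced by a free action with the same orbits in which $a$ is ergodic. Define $\kappa(g,x)\in G$ by $gx=\kappa(g,x)x$.

Let $T$ be an ergodic transformation of a space $W$ with flow $\Phi$. Let $a$ act trivially on $W$, let $b$ act by $T$, and consider the diagonal action of $\F$ on $X_0\times W$. An invariant function on its Maharam extension does not depend on the $X_0$-coordinate, because $a$ is ergodic. So this action is ergodic with flow $\Phi$. It is non-amenable, since the non-amenable group $\langle a,bab^{-1}\rangle$ acts freely and preserves a probability measure.

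Now let $\F$ act on $G\times X_0\times W$ by $g(h,x,y)=(h\kappa(g,x)^{-1},gx,gy)$. The first coordinate is injective on each orbit, so the quotient is a standard measure space. Left multiplication in the first coordinate gives a nonsingular action of $G$ on the quotient. It is free, because $(h,x,y)\mapsto hx$ is an equivariant map to $X_0$. The set $\{e\}\times X_0\times W$ embeds in the quotient and meets every orbit, and the relation induced on it is the orbit relation of $\F$. Hence the action of $G$ is ergodic and non-amenable, with flow $\Phi$.
\end{proof}

\subsection{Locally compact groups}

Let $G$ be a locally compact second countable group with a free nonsingular action on $(X,\mu)$. We use the following facts from \cite{Fo,FHM,CFW}. There is a \emph{cross section} $Y\subset X$: a set meeting almost every orbit such that $(g,y)\mapsto gy$ is injective on $\mathcal U\times Y$ for some neighbourhood $\mathcal U$ of the identity. There is a unique measure class on $Y$ whose product with Haar measure corresponds to $\mu$ on $\mathcal UY$. The restriction $R$ of the orbit relation to $Y$ is countable and nonsingular. It is ergodic, or amenable, exactly when the action is. The crossed product $L^\infty(X)\rtimes G$ is stably isomorphic to $L(R)$.

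If $G$ is not unimodular, $R$ has no invariant measure in its class, even for a pmp action. This is why the theorem of \cite{BHI} on pmp relations does not apply.

\begin{theorem}\label{t:lc}
Let $G$ be a non-amenable locally compact second countable group. Every free ergodic pmp action of $G$ has an unclassifiable family of free ergodic pmp extensions whose crossed products all have the same flow of weights.
\end{theorem}

\begin{proof}
A pmp action of a non-amenable group is non-amenable \cite[Proposition 4.3.3]{Zi}. So Theorem~\ref{t:main} applies to the cross section relation $R$. We lift each extension $\pi:Z_f\to Y$ to an action of $G$, as is done for unimodular groups in \cite[Proposition 8.3]{BHI}.

Choose a map $j:X\to Y$ with $j(x)\in Gx$ and with $j(gy)=y$ for $(g,y)\in\mathcal U\times Y$. Put
\[
X_f=\{(x,z)\in X\times Z_f:j(x)=\pi(z)\},
\]
with the measure determined by $\mu$ and the fibre measures of $\pi$. Let $g(x,z)=(gx,z')$, where $z'$ is the unique point of $[z]_{R_f}$ above $j(gx)$. This action is free. It is pmp because $R_f$ preserves the fibre measures. The set $\{(\pi(z),z):z\in Z_f\}$ is a cross section for it, with relation $R_f$. Hence the action is ergodic, and its crossed product is stably isomorphic to $L(R_f)$, whose flow of weights is that of $L(R)$. Isomorphic extensions give conjugate actions, so the theorem follows from Theorem~\ref{t:main}.
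\end{proof}

Every locally compact second countable group has a free ergodic pmp action. Thus Theorems~\ref{t:countable} and~\ref{t:lc} give Theorem~\ref{t:introgroups}.

\medskip
\noindent{\bf Open Problems:} We close with three questions that our method leaves open.\\
1) For a non-amenable relation of type $III$, is isomorphism of flow-preserving extensions non-Borel, as it is in type $II_1$ \cite{GaL}?\\
2) If $L(R)$ is full, can the factors in Theorem~\ref{t:main} be chosen full, with the same $\tau$-invariant as $L(R)$?\\
3) Can one exhibit an explicit Cantor set of parameters in Theorem~\ref{t:main}(2)?

\end{document}
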